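# Self-trapping of Brownian paths with bounded pair potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Brownian motion weighted by a bounded, translation invariant pair potential of positive type with power-law decay in time. This class contains the path measures of polarons coupled to gapless fields. We determine exactly for which decay exponents the particle localizes at strong coupling, and we prove that Spohn's roughening transition occurs. In the localized phase there are infinite-volume Gibbs measures without any external potential. We also find the order of the mean square displacement in the subdiffusive phases. For the critical Ohmic interaction $v(x)/(1+t)^2$ the effective mass is finite at every coupling.

## 1. Introduction

Let $\mathcal W$ be the law of standard Brownian motion in $\mathbb R^d$ started at $0$. For $\alpha>0$ put
$$\mu_T(dx)=\frac1{Z_T}\exp\Big(\alpha\iint_{0<s<t<T}W(x_t-x_s,t-s)\,ds\,dt\Big)\mathcal W(dx),\tag{1}$$
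and write $E_T$ for its expectation. Such measures describe a quantum particle coupled to a Bose field. We call $\limsup_T dT/E_T|x_T|^2$ the effective mass.

Osada and Spohn [13] and Betz [1] constructed infinite-volume limits when the path is also held by an external potential $V$ that has a bound state. The basic question for $V=0$ is whether the interaction alone can trap the particle. Spohn [14] identified this self-trapping problem with a roughening transition of (1), and argued that it requires slow decay of $W$ in time. See also [6] for the physical picture.

The best previous results are the following.

* If $W$ decays fast in time, the path is diffusive at every coupling [14, 5, 12, 2]. Upper bounds on the diffusion constant for bounded $W$ are given in [3].
* For slow decay, Betz, Schmidt and Sellke [4] treat $W=-f(x)/(1+t^\gamma)$, where $f$ grows at least like $|x|^p$, $0<p\le2$. For $f=|x|^p$ they prove bounded mean square displacement when $\gamma<1+p/2$, and subdiffusive upper bounds when $\gamma<2+p/2$. Their method needs the growth of $f$, and they leave the bounded case open.

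Polaron models with an ultraviolet cutoff have bounded pair potentials. To my knowledge, neither localization, nor subdiffusion, nor a transition in $\alpha$ had been proved for any bounded $W$ that is integrable in time and decays in space.

### Assumptions

Throughout,
$$W(x,t)=\int_{\mathbb R^d}\cos(k\cdot x)J(k,t)\,dk,\qquad J\ge0.$$
We assume the following two bounds, with exponents $\gamma>1$, $\theta\ge0$ and $a>0$.

**(U)** With $\tau=1+t$,
$$J(k,t)\le C\tau^{-\gamma}|k|^{-d}\min\{(\tau^\theta|k|)^a,(\tau^\theta|k|)^{-3}\}.$$

**(L)** There is a measure $\nu(dk,d\omega)$ on $\mathbb R^d\times[0,\infty)$ with $J(k,t)\,dk\ge\int e^{-\omega t}\nu(dk,d\omega)$ for all $t\ge0$. For some $c_0>0$ and all $\ell\ge1$, the density $\nu_\ell(k)$ of $\nu(dk\times[0,1/\ell])$ satisfies
$$\nu_\ell(k)\ge c_0\,\ell^{a\theta-\gamma}|k|^{a-d}\qquad\text{for }|k|\le c_0\ell^{-\theta}.$$

Informally, $W(x,t)\approx t^{-\gamma}v(x/t^\theta)$. Put
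$$\xi=\gamma+2\theta .$$
By (U), $W$ is $C^2$ in $x$, with $|W|\le C(1+t)^{-\gamma}$ and $|\nabla^2W|\le C(1+t)^{-\xi}$.

**Product potentials.** Let $W=v(x)g(t)$ with $g\asymp(1+t)^{-\gamma}$, $0\le\hat v(k)\le C(1+|k|)^{-d-3}$, and $\hat v\ge c>0$ near $0$. The assumptions hold with $\theta=0$, $a=d$ and $\nu=c\,\hat v(k)\,dk\,\omega^{\gamma-1}e^{-\omega}d\omega$.

**Polarons.** The Hamiltonian
$$-\tfrac12\Delta+\int|k|^z a_k^*a_k\,dk+\sqrt\alpha\int_{|k|\le1}|k|^{(a-d)/2}\big(e^{ik\cdot x}a_k+e^{-ik\cdot x}a_k^*\big)\,dk$$
leads to $J=|k|^{a-d}e^{-|k|^zt}1_{|k|\le1}$. Under the stability condition $a>z>0$, the assumptions hold with $\theta=1/z$ and $\gamma=a/z$. The massless Nelson model has $d=3$, $z=1$, $a=2$.

### Results

In the next two theorems, $\asymp$ is uniform over $T$ and over $0\le s<t\le T$ with $\tau:=t-s\ge2$. The constants may depend on $\alpha$.

**Theorem 1 (self-trapping).** Suppose that $\gamma<2$ and $\xi\le3$, or that $\gamma=2$ and $0<\theta<\frac12$. There is $\alpha_1<\infty$ such that for $\alpha>\alpha_1$,
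$$E_T|x_t-x_s|^2\asymp\sigma_\xi(\tau):=\begin{cases}1,&\xi<2,\\ \log\tau,&\xi=2,\\ \tau^{\xi-2},&2<\xi<3,\\ \tau/\log\tau,&\xi=3.\end{cases}$$
If $\gamma+a(\frac12-\theta)<2$, one can take $\alpha_1=0$.

**Theorem 2 (diffusion).** We have $E_T|x_t-x_s|^2\asymp\tau$ in each of the following cases:

1. $\xi>3$, for every $\alpha$;
2. $\gamma>2$, for every $\alpha$;
3. $\gamma=2$ and $\theta=0$, for every $\alpha$ (if $d=1$, assume $a>\frac12$);
4. $\gamma+\min(a,d,2)(\frac12-\theta)>2$, for all sufficiently small $\alpha$.

Cases 1 and 2 are versions of the known short-range results, included for completeness. Cases 3 and 4 are new.

Spohn defines localization by switching off a harmonic trap. Let $\mu_{T,\varepsilon}\propto e^{-\varepsilon\int_0^T|x_t|^2dt}\mu_T$, with expectation $E_{T,\varepsilon}$. We use a time-averaged form of his criterion as described in [4]. The particle is *localized* if, for some $R$,
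$$\limsup_{\varepsilon\downarrow0}\limsup_{T\to\infty}\frac1T\int_0^T\mu_{T,\varepsilon}(|x_t|\le R)\,dt>0 .$$

A *Gibbs measure* is a probability measure on $C(\mathbb R,\mathbb R^d)$ as in [1], but with $V=0$. That is, given the path outside $[-S,S]$, its conditional law is the Brownian bridge weighted as in (1) by all pairs with at least one time in $[-S,S]$.

**Theorem 3 (symmetry breaking).**

(a) If $\xi<2$ and $\alpha>\alpha_1$, then $\sup_{\varepsilon,T,t}E_{T,\varepsilon}|x_t|^2<\infty$, so the particle is localized. For every $y\in\mathbb R^d$ there is a stationary Gibbs measure with mean $y$ and finite variance.

(b) If $\xi\ge2$, then for every $\alpha$ the particle is not localized and there is no Gibbs measure.

(c) In case 4 of Theorem 2, the particle is not localized.

For product potentials the theorems give the following picture.

| Decay and dimension | Small $\alpha$ | Large $\alpha$ |
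|---|---|---|
| $\gamma\ge2$ | diffusive | diffusive |
| $1<\gamma<2$, $d\ge2$ | diffusive | localized |
| $3/2<\gamma<2$, $d=1$ | diffusive | localized |
| $1<\gamma<3/2$, $d=1$ | localized | localized |

The polaron localizes at strong coupling if and only if $a<2z-2$. It has a transition from diffusion to localization if $d\ge2$ and $z+2<a<2z-2$. With quadratic dispersion and constant form factor in three dimensions, $E_T|x_T|^2\asymp\sqrt T$ at every coupling.

We also settle the range $1+p/2\le\gamma<2$ left open in [4] for power potentials.

**Corollary 4.** Let $W=-|x|^p/(1+t^\gamma)$ with $0<p<2$ and $1<\gamma<2$. Then $\sup_TE_T|x_T|^2<\infty$ for every $\alpha>0$.

Theorems 1 and 2 do not cover the point $(\gamma,\theta)=(2,\frac12)$, nor strong coupling at $(2,0)$ when $d=1$ and $a\le\frac12$. They leave weak coupling undecided between the two stated criteria. We also do not exclude an intermediate phase between diffusion and localization.

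### Method

The interaction is ferromagnetic in the spins $e^{ik\cdot x_t}$. There is a continuum of such spins and the symmetry group is not compact, so the usual infrared bound [9, 7] cannot be summed over components.

The main new step is Proposition 9. We apply the chessboard estimate to an infinite, translation invariant loop measure. This moves all blocks of small diameter into one ball at bounded cost per block. Inside that ball the position is almost a linear function of the spins, so Gaussian domination applies to it. An induction over scales then removes the restriction on the diameter.

Below, constants never depend on $T$, on times or scales, or on the cutoff $M$. In Sections 4.1, 4.2 and 6.2 they are also independent of $\alpha$.

## 2. A comparison inequality

The following inequalities are those of Ginibre [10], Messager, Miracle-Solé and Pfister [11], and Fröhlich and Park [8], adapted to our setting.

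Let $\mathcal G$ be a centred Gaussian measure on continuous paths over a compact time set. For $e=(k,s,t)$ put $\varphi_e(x)=k\cdot(x_t-x_s)$. For a finite measure $\Lambda$ on such triples, let $\langle\cdot\rangle_{\mathcal G,\Lambda}$ be the expectation for the probability measure proportional to $\exp(\int\cos\varphi_e\,d\Lambda)\,\mathcal G$.

**Lemma 5.** Let $\mathcal G'$ be another centred Gaussian measure, possibly $\delta_0$, and let $0\le\Lambda'\le\Lambda$. For every continuous linear functional $\varphi$,
$$\langle\cos\varphi\rangle_{\mathcal G,\Lambda}\ge\langle\cos\varphi\rangle_{\mathcal G*\mathcal G',\Lambda'},\qquad\langle\varphi^2\rangle_{\mathcal G,\Lambda}\le\langle\varphi^2\rangle_{\mathcal G*\mathcal G',\Lambda'},\tag{2}$$
$$\langle e^\varphi\rangle_{\mathcal G,\Lambda}\le e^{\operatorname{Var}_{\mathcal G}(\varphi)/2}.\tag{3}$$

*Proof.* Condition on the $\mathcal G'$ summand. This replaces $\varphi_e,\varphi$ by $\varphi_e+\psi_e,\varphi+\psi$ with fixed phases.

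Let $x,x'$ be independent with law $\mathcal G$. Then $u=(x'+x)/2$ and $v=(x'-x)/2$ are independent and identically distributed. Put $A=\varphi(u)+\psi/2$ and $B=\varphi(v)+\psi/2$, and define $A_e,B_e$ likewise. Then
$$\cos\varphi(x)-\cos(\varphi(x')+\psi)=2\sin A\sin B.$$
The exponents of the two weights add up to
$$\int\cos A_e\cos B_e\,d(\Lambda+\Lambda')+\int\sin A_e\sin B_e\,d(\Lambda-\Lambda').$$
Expand the exponential. Every term is an integral, against a positive measure, of expressions $E[F(u)F(v)]\ge0$. This proves the first inequality. Replacing $\varphi$ by $\epsilon\varphi$ and letting $\epsilon\to0$ gives the second.

By the Cameron–Martin formula, the left side of (3) equals $e^{\operatorname{Var}(\varphi)/2}Z_\psi/Z_0$, where $Z_\psi$ is the partition function with certain phases $\psi_e$. Expand it into Gaussian characteristic functions. These are positive, so $Z_\psi\le Z_0$. ∎

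In particular, $E_T|x_t-x_s|^2$ is nonincreasing in $\alpha J$ and is at most $d|t-s|$.

## 3. The loop measure

Sections 3 and 4 use only (L) and the finiteness of $\nu$.

Let $\mathbb T=\mathbb R/2T\mathbb Z$, and put $g_\omega(t)=e^{-\omega t}+e^{-\omega(2T-t)}$ for $0\le t\le2T$. Regard $\mathcal H=L^2(\nu;\mathbb C)$ as a real Hilbert space. On $L^2(\mathbb T;\mathcal H)$ define the bounded quadratic form
$$Q(f)=\frac\alpha{32}\iint_{\mathbb T^2}\int g_\omega(t-s)|f_t-f_s|^2\,d\nu\,ds\,dt .$$
For a loop $x$, put $\Phi_t(k,\omega)=e^{ik\cdot x_t}$.

Take the Brownian loop on $\mathbb T$ with $x_0=0$ and variance parameter $2$. Weight it by $e^{-Q(\Phi)}$ and normalize. Call the result $\mathsf P$, with expectation $\mathsf E$. Since $|\Phi_t-\Phi_s|^2=2-2\cos(k\cdot(x_t-x_s))$, Lemma 5 applies to $\mathsf P$.

**Lemma 6.** For $s,t\in[0,T]$ we have $E_T|x_t-x_s|^2\le\mathsf E|x_t-x_s|^2$.

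*Proof.* The even and odd parts of the Brownian loop are independent. Computing covariances shows that the even part is a standard Brownian motion on $[0,T]$. By (2), deleting the odd part lowers second moments. What remains is a measure of the form (1) whose coupling, for $s<t$, is
$$\tfrac\alpha4\int\big(g_\omega(t-s)+g_\omega(t+s)\big)\nu(dk,d\omega)\le\alpha J(k,t-s)\,dk .$$
Apply (2) again. ∎

Let $\mathsf L=\int_{\mathbb R^d}\operatorname{Law}_{\mathsf P}(y+x)\,dy$. This infinite measure is invariant under translations of $\mathbb R^d$ and under rotations and reflections of $\mathbb T$. Let $\mathsf L_M$ be its restriction to $\{\sup_t|x_t|\le M\}$, which has mass at most $CM^d$. Let $\mathsf P_M$ be the normalization of $\mathsf L_M$, with expectation $\mathsf E_M$.

A *scale* is a number $L=2^{-i}T$ with $i=0,1,\dots$. At scale $L$, the points of $L\mathbb Z$ divide $\mathbb T$ into $n=2T/L$ closed *blocks* $B_1,\dots,B_n$. A *block function* is a nonnegative measurable function $G$ of a path on $[0,L]$ that is invariant under time reversal. Write $G(B)$ for its value on $x|_B$.

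**Lemma 7.** (a) For block functions $G_1,\dots,G_n$,
$$\mathsf L\Big(\prod_iG_i(B_i)\Big)\le\prod_i\mathsf L\Big(\prod_jG_i(B_j)\Big)^{1/n}.\tag{4}$$
The same holds for $\mathsf P$ if the $G_i$ are invariant under spatial translations.

(b) For all $M>0$ and $h\in L^2(\mathbb T;\mathcal H)$ we have $\mathsf E_Me^{2Q(\Phi,h)}\le e^{Q(h)}$.

*Proof.* Split $\mathbb T$ at $0$ and $T$, and put $f_\pm(t)=f(\pm t)$ for $t\in[0,T]$. Since
$$g_\omega(t+s)=e^{-\omega t}e^{-\omega s}+e^{-\omega(T-t)}e^{-\omega(T-s)},$$
we can write
$$-Q(f)=A(f_+)+A(f_-)+\langle Nf_+,Nf_-\rangle,$$
with $A$ real and $N$ mapping into a real Hilbert space. Hence $e^{-Q(f)}$ is a positive semidefinite kernel in $(f_+,f_-)$. Under the unweighted loop measure, the two halves are independent and identically distributed given $x_0,x_T$. The cutoff factorizes over the halves. So $\mathsf L_M$ is reflection positive, about any pair of antipodal points.

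The chessboard estimate [7, Theorem 4.1] states that a cyclically invariant, reflection positive multilinear form $F$ in an even number $n$ of arguments satisfies
$$|F(G_1,\dots,G_n)|\le\prod_iF(G_i,\dots,G_i)^{1/n}.$$
This gives (4) for $\mathsf L_M$ and bounded $G_i$. Monotone convergence gives (4) in general. For translation invariant $H\ge0$, $\mathsf L_M(H)$ divided by the volume of the ball of radius $M$ tends to $\mathsf EH$. This proves (a).

For (b) we follow [9, 7]. Let $Z(h)=\mathsf E_Me^{Q(\Phi)-Q(\Phi-h)}$. The same kernel and the Cauchy–Schwarz inequality give $Z(h)^2\le Z(h^+)Z(h^-)$, where $h^\pm$ are the even extensions of the two halves of $h$.

Consider the functions that are constant on the blocks of a fixed scale and take values in a fixed finite set. Among them choose a maximizer of $Z$ with the fewest jumps. If it had a jump, reflecting there would give a maximizer with fewer jumps. So it is constant in time, and the maximum is $1$. By density, $Z(h)\le1$ for all $h$, which is (b). ∎

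For a translation invariant block function put
$$\|G\|_L=\Big(\mathsf E\prod_iG(B_i)\Big)^{1/n}.$$
For an event, $\|\cdot\|_L$ refers to its indicator. By Lemma 7(a),
$$\mathsf EG(B_1)\le\|G\|_L,\qquad\Big\|\sum_jG_j\Big\|_L\le\sum_j\|G_j\|_L.\tag{5}$$
The second bound follows by expanding the product, and holds for countable sums.

## 4. The upper bounds in Theorem 1

### 4.1 A local infrared bound

Call $\Psi:\mathbb R^d\to\mathbb R^d$ a *probe of variance $\mathsf v$ at scale $L$* if
$$\log\mathsf E_M\exp\Big(\frac1L\int_{\mathbb T}u_t\cdot\Psi(x_t)\,dt\Big)\le\frac{\mathsf v}L\int_{\mathbb T}|u_t|^2dt\tag{6}$$
for every $M$ and every $u\in L^2(\mathbb T;\mathbb R^d)$ with mean zero on each block.

**Lemma 8.** Fix an integer $m\ge2$. There are maps $\Psi_R$ with
$$|\Psi_R(x)-x|\le C|x|^mR^{1-m}$$
and the following property. Whenever $1\le\ell\le L$ and $R\ge\ell^\theta$, the map $\Psi_R$ is a probe at scale $L$ of variance
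$$\mathsf v=C\alpha^{-1}L\,\ell^{\gamma-3}R^2(R/\ell^\theta)^a.\tag{7}$$
If $R_1,\dots,R_N$ are distinct powers of $2$, with variances $\mathsf v_i$ of the form (7), then $N^{-1}\sum_i\Psi_{R_i}$ is a probe of variance $N^{-2}\sum_i\mathsf v_i$.

*Proof.* Monomials are linearly independent on open sets. So there is a smooth $\mathbb R^d$-valued $\zeta$, compactly supported in $\{c_0/2<|k|<c_0\}$, with $\int k_i\zeta_j\,dk=\delta_{ij}$ and all other moments of order less than $m$ equal to zero. Put
$$\Psi_R(x)=R\int\sin(k\cdot x/R)\zeta(k)\,dk.$$
Taylor's theorem gives the first claim.

The exponent in (6) equals $\langle f,\Phi\rangle$, where
$$f_t(k,\omega)=\frac iL\,1_{\omega\le1/\ell}\,\frac{R^{d+1}u_t\cdot\zeta(Rk)}{\nu_\ell(k)}.$$
By (L), $\|f\|^2\le CL^{-2}R^{2+a}\ell^{\gamma-a\theta}\|u\|^2$.

The form $Q$ is given by a Fourier multiplier $\mathcal A$ in the time frequency $p\in\frac\pi T\mathbb Z$. For $\omega\le1/\ell$,
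$$\mathcal A(p,\omega)=\frac\alpha{16}\int_{\mathbb T}g_\omega(t)(1-\cos pt)\,dt\ge c\alpha\ell\min(1,p^2\ell^2)\ge c\alpha\frac{\ell^3}{L^2}\min(1,p^2L^2).$$
The primitive of $f$ in time vanishes at all block endpoints, so its norm is at most $L\|f\|$. Therefore
$$\langle f,\mathcal A^{-1}f\rangle\le C\alpha^{-1}L^2\ell^{-3}\|f\|^2.$$
Lemma 7(b) with $h=\frac12\mathcal A^{-1}f$ gives (7).

For distinct $R_i$, the functions $f$ have disjoint supports in $k$. So there are no cross terms in $\langle f,\mathcal A^{-1}f\rangle$, and the last claim follows. ∎

For a path on a block, let $D$ be the diameter of its range. Divide the block into $b$ equal parts, and let $D_b\le D$ be the largest distance between the time averages of the path over two parts.

**Proposition 9.** Let $r,s>0$, and let $\Psi$ be a probe of variance $\mathsf v$ at scale $L$. Suppose that
$$|\Psi(x)-x|\le\frac{s}{4\sqrt d}\qquad\text{for }|x|\le M:=(1+\sqrt d)r.$$
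Then
$$\|D\le r,\ D_b\ge s\|_L\le C_d\,b^2\exp\Big(-\frac{s^2}{32\,d\,b\,\mathsf v}\Big).$$

*Proof.* Let $A_i$ be the event in question on block $B_i$, and let $A=\bigcap_iA_i$. Then
$$r^d\,\mathsf P(A)=\mathsf L\big(A,\ x_0\in[0,r)^d\big).$$
Let $rz_i+[0,r)^d$, with $z_i\in\mathbb Z^d$, be the cube containing the path at the left end of $B_i$. On the event on the right, $z_1=0$ and $|z_{i+1}-z_i|_\infty\le1$. So there are at most $3^{dn}$ possible sequences $(z_i)$. Moreover, $|x_t-rz_i|\le M$ on $B_i$.

For each sequence, apply (4) to the events $A_i\cap\{\sup_{B_i}|x_t-rz_i|\le M\}$. By translation invariance of $\mathsf L$, every factor on the right of (4) equals $\mathsf L_M(A)^{1/n}$. Since $\mathsf L_M$ has mass at most $Cr^d$, we obtain
$$\mathsf P(A)\le C\,3^{dn}\,\mathsf P_M(A).\tag{8}$$

Under $\mathsf P_M$, on the event $A$, each block has two parts $I,I'$ and a coordinate $j$ such that the average of $\Psi_j(x_t)$ over $I$ exceeds that over $I'$ by at least $s/(2\sqrt d)$. There are at most $(db^2)^n$ such choices.

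For a given choice, put $u=yb(1_I-1_{I'})e_j$ on each block, with $y>0$. By (6) and Markov's inequality, this choice has probability at most
$$\exp\Big(n\Big(2b\mathsf vy^2-\frac{ys}{2\sqrt d}\Big)\Big).$$
Optimize over $y$, sum over the choices, insert the result in (8), and take $n$-th roots. ∎

### 4.2 Induction over scales

We start from a Brownian bound, valid for every $\alpha$ and every scale:
$$\|D>s\sqrt L\|_L\le e^{-s}\qquad\text{for }s\ge K_0(d).\tag{9}$$
To prove it, let $\Omega_j$ be the largest absolute increment of a coordinate over the $2^j$ dyadic parts of a block. Choose one part, coordinate and sign in every block. The sum of the chosen increments has variance at most $2nL2^{-j}$ under the Brownian loop. So (3) and a union bound give
$$\|\Omega_j>y\|_L\le2d\,2^j\exp\big(-2^jy^2/(4L)\big).$$
Now use $D\le2\sqrt d\sum_{j\ge0}\Omega_j$ and (5), with $y=cs\sqrt L\,2^{-j/4}$. This proves (9).

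**Proposition 10.** For $0<\kappa\le\frac12$ there are constants $K$ and $\Gamma_*$ with the following property. Let $L_0\ge1$ and $r(L)=L_0^{1/2}(L/L_0)^\kappa$. Suppose that
$$\Gamma(L):=\alpha L^{2-\gamma}\min\Big\{\Big(\frac{r(L)}{L^\theta}\Big)^2,\Big(\frac{L^\theta}{r(L)}\Big)^a\Big\}\ge\Gamma_*\qquad\text{for all }L\ge L_0.$$
Then, at every scale $L$,
$$\|D>s\,r(L)\|_L\le e^{-s}\qquad\text{for }s\ge K.\tag{10}$$

*Proof.* Fix a power of two $b$ with $b^\kappa\ge11$, and put $K=\max(K_0,\log(10b))$. For $L\le L_0$ we have $r(L)\ge\sqrt L$, so (9) applies.

Let $L>L_0$, and assume (10) at scale $L/b$. Put $r=r(L/b)$ and
$$Y=\sum_I\big(D(I)/r-K\big)_+,$$
where $I$ runs over the $b$ parts of a block. By the definition of the norms, (5) and the induction hypothesis,
$$\|e^{Y/2}\|_L=\big\|e^{(D/r-K)_+/2}\big\|_{L/b}^{\,b}\le\Big(1+\sum_{i\ge0}e^{(i+1)/2}e^{-K-i}\Big)^b\le(1+5e^{-K})^b\le2 .$$
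Hence $\|Y>4s\|_L\le2e^{-2s}\le\frac12e^{-s}$ for $s\ge K$.

Now suppose that $Y\le4s$ and $D>s\,r(L)\ge11sr$. Continuity of the path gives
$$D\le\sum_ID(I)\le(bK+4s)r.$$
This forces $s\le bK/7$ and $D\le2bKr$. We also have
$$D\le D_b+2\max_ID(I)\le D_b+10sr,$$
so $D_b\ge r$. It therefore suffices to prove
$$\|D\le2bKr,\ D_b\ge r\|_L\le\tfrac12e^{-bK}.\tag{11}$$

Use Lemma 8 with $m=2$, $\ell=L$ and $R=\max(L^\theta,C_1r)$. If $C_1$ is large enough in terms of $b,K,d,c_0$, Proposition 9 applies to the event in (11). By (7), $r^2/\mathsf v\ge c\,\Gamma(L)$, with $c$ independent of $\alpha$ and $L_0$. So (11) holds once $\Gamma_*$ is large enough. ∎

### 4.3 Conclusion

We may assume $\theta>0$. Indeed, (L) with exponents $(\gamma,0,a)$ implies (L) with $(\gamma+a\epsilon,\epsilon,a)$. For small $\epsilon$ this preserves $\xi<2$, and it leaves $\gamma+a(\frac12-\theta)$ unchanged.

Suppose first that $\xi<3$. Choose $\kappa=\xi/2-1$ if $\xi>2$, and $\kappa=\theta/4$ if $\xi\le2$. The two powers of $L$ in $\Gamma(L)$ are $2-\xi+2\kappa$ and $2-\gamma+a(\theta-\kappa)$. Both are nonnegative, so for $L\ge L_0$,
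$$\Gamma(L)\ge\Gamma(L_0)=\alpha\min\big\{L_0^{3-\xi},\,L_0^{2-\gamma-a(1/2-\theta)}\big\}.$$
Thus (10) holds with $L_0=1$ whenever $\alpha>\Gamma_*$. If $\gamma+a(\frac12-\theta)<2$, it holds for every $\alpha>0$, with $L_0$ large.

From here on, constants may depend on $\alpha$. By (9), $\mathsf ED_2^2\le CL$ at every scale. We claim that at large scales
$$\mathsf ED_2^2\le\begin{cases}CL^{\xi-2},&\xi<3,\\ CL/\log L,&\xi=3.\end{cases}\tag{12}$$

*Case $2<\xi<3$.* This follows from (10), (5) and $D_2\le D$.

*Case $\xi\le2$.* Take $r=L^{\theta/2}$. By (10), $\mathsf E[D^2;D>r]\le CL^{-2}$. Use the probe $\Psi_R$ with $\ell=L$ and $R=L^\theta$, whose variance is $\mathsf v=CL^{\xi-2}$. For a sufficiently large fixed $m$, its error on $|x|\le(1+\sqrt d)r$ is at most $C/L$. So Proposition 9 applies for all $s\ge C'/L$. Integrating in $s$ gives
$$\mathsf E[D_2^2;D\le r]\le C(L^{-2}+\mathsf v).$$

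*Case $\xi=3$.* Here $\theta>\frac12$. Fix $\frac12<\theta_1<\theta_2<\theta$ and take $r=L^{\theta_1}$. By (9), $\mathsf E[D^2;D>r]\le CL^{-2}$. Average the probes $\Psi_R$ over the powers of two $R\in[L^{\theta_2},L^\theta]$, with $\ell=R^{1/\theta}$. Each has variance $CL$, so the average has variance $CL/\log L$. For large $m$ its error is again at most $C/L$, and we conclude as in the previous case. No condition on $\alpha$ is needed.

This proves (12). Finally, let $S(p)=\mathsf E|\hat x(p)|^2$ for $p\ne0$, where $\hat x(p)$ are the Fourier coefficients of the loop. By rotation invariance and Parseval's identity, at scale $L$,
$$\mathsf ED_2^2=\sum_{p\ne0}\frac{16\sin^4(pL/4)}{(pL/2)^2}S(p)\ge c\sum_{\pi\le|p|L<2\pi}S(p).$$
As $L$ runs over the scales, these shells cover all $p\neq0$. Hence
$$\mathsf E|x_t-x_s|^2=\sum_{p\ne0}4\sin^2(p\tau/2)S(p)\le C\sum_L\min(1,\tau^2/L^2)\,\mathsf ED_2^2\le C\sigma_\xi(\tau).$$
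Lemma 6 now gives the upper bounds in Theorem 1.

## 5. Lower bounds

We use an argument of Mermin–Wagner type. For a random vector $Y$, let $I(Y)$ be the least constant such that
$$|E\operatorname{div}f(Y)|^2\le I(Y)\,E|f(Y)|^2\tag{13}$$
for all $C^1$ vector fields $f$ with bounded derivative. Then
$$E|Y|^2\ge\frac{d^2}{I(Y)},\qquad E|Y|^{-\rho}\le C_\rho I(Y)^{\rho/2}\quad\text{for }0<\rho<\min(d,2).\tag{14}$$

For the first bound take $f(y)=y$. For the second bound in $d=1$, taking primitives of bump functions shows that $Y$ has a density bounded by $I(Y)^{1/2}$, which suffices.

For $d\ge2$ and $1\le\rho<2$, take $f=y(|y|^2+\epsilon)^{-\rho/2}$ and put $N=E(|Y|^2+\epsilon)^{-\rho/2}$. Then (13) and Jensen's inequality give $(d-\rho)^2N^2\le I(Y)N^{2-2/\rho}$. Let $\epsilon\to0$. Smaller $\rho$ follow by Jensen's inequality.

**Lemma 11.** Suppose $|E_T\Delta W(x_v-x_u,v-u)|\le j(v-u)$ for all $0\le u<v\le T$. Let $h$ be Lipschitz and compactly supported, with $|h(t)-h(s)|=1$. Then, under $\mu_T$,
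$$I(x_t-x_s)\le\mathcal E_j(h):=d\|h'\|_2^2+\alpha\int_0^\infty j(v)\,\|h(\cdot+v)-h\|_2^2\,dv .$$

*Proof.* Let $H$ be the exponent in (1), and let $\partial_i$ be the derivative in the direction $(h-h(0))e_i$. Gaussian integration by parts gives $E_T\partial_iG=E_T[G\Sigma_i]$, where $\Sigma_i=\int_0^Th'\,dx^i-\partial_iH$. Taking $G=\Sigma_i$ shows that
$$\sum_iE_T\Sigma_i^2=\sum_iE_T\partial_i\Sigma_i\le\mathcal E_j(h).$$
Now take $G=f_i(x_t-x_s)$, sum over $i$, and apply the Cauchy–Schwarz inequality. ∎

We use two test functions, each translated to be centred at $s$.

**The tent.** Let $\chi_\tau(u)=(1-|u|/\tau)_+$. Then $\|\chi_\tau(\cdot+v)-\chi_\tau\|_2^2\le C\min(v^2/\tau,\tau)$. For $j=C(1+v)^{-\xi}$ this gives
$$\mathcal E_j(\chi_\tau)\le\begin{cases}C\tau^{2-\xi},&1<\xi<3,\\ C\tau^{-1}\log\tau,&\xi=3,\\ C\tau^{-1},&\xi>3.\end{cases}$$
Also $\mathcal E_j(\chi_1)\le C$. We use $\chi_1$ when $\xi<2$ or when $\tau$ is bounded.

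**The logarithmic profile.** Let $4^n\le\tau<4^{n+1}$ with $n\ge1$, and put $h=n^{-1}\sum_{i=n+1}^{2n}\chi_{2^i}$. Then $|h'(u)|\le Cn^{-1}(2^n+|u|)^{-1}$ and $\|h\|_2\le C2^n/n$. Therefore
$$\|h(\cdot+v)-h\|_2^2\le Cn^{-2}\min(2^{-n}v^2,\,v,\,4^n).$$
The middle bound uses $\int(\log|u+v|-\log|u|)^2du=Cv$. Consequently, for $q\ge0$,
$$j(v)=C(1+v)^{-2}\log^{-q}(e+v)\quad\Longrightarrow\quad\mathcal E_j(h)\le C'(\log\tau)^{-1-q}.\tag{15}$$

By (U), Lemma 11 always applies with $j=C(1+v)^{-\xi}$. Together with (14), and with (15) for $q=0$ when $\xi=2$, these estimates give all the lower bounds in Theorem 1. They also give case 1 of Theorem 2. Theorem 1 is proved.

## 6. The remaining cases of Theorem 2

Only lower bounds are needed. Fix $0<\eta<\min(a,d,2)$ and let
$$w(x)=c\int_0^\infty e^{-u|x|^2/2}\min(u^{\eta/2},u^{-3/2})\frac{du}u,$$
with $c$ chosen so that $w(0)=1$. Then $w\in C_b^2$, $0<w\le\min(1,C|x|^{-\eta})$, and $|\nabla w|\le C\min(1,|x|^{-1})$.

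Restricting the integral to $u\in[|k|^2,2|k|^2]$ shows that $\hat w(k)\ge c|k|^{-d}\min(|k|^\eta,|k|^{-3})$. By (U) and (2), after multiplying $\alpha$ by a constant, we may therefore assume
$$W(x,t)=(1+t)^{-\gamma}w\big(x/(1+t)^\theta\big)>0.\tag{16}$$

We use the Poisson representation of [12, 2]. Given $x\sim\mu_T$, draw a Poisson set of intervals $(s,t)\subset[0,T]$ with intensity $\alpha W(x_t-x_s,t-s)\,ds\,dt$. The Poisson normalization cancels the weight in (1). So, given the intervals, $x$ has density proportional to $\prod_iW(x_{t_i}-x_{s_i},t_i-s_i)$ with respect to $\mathcal W$. This density involves only increments over the covered set. Hence:

**(G)** Given the intervals, $x_t-x_s$ is the sum of an $N(0,U\,\mathrm{Id})$ vector and an independent vector, where $U$ is the length of the uncovered part of $[s,t]$.

A point $u$ is uncovered with probability $E_Te^{-X_u}$, where
$$X_u=\alpha\iint_{s<u<t}W(x_t-x_s,t-s)\,ds\,dt.$$
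Therefore
$$E_T|x_t-x_s|^2\ge d\int_s^tE_Te^{-X_u}du\ge d\int_s^te^{-E_TX_u}du.\tag{17}$$
If $\gamma>2$, then $X_u$ is uniformly bounded. This proves case 2.

### 6.1 The Ohmic case

Let $\gamma=2$ and $\theta=0$. Choose $\eta$ as above and $0<\rho<\min(d,2)$ such that $\rho+2\eta>2$. This is possible if $d\ge2$, or if $d=1$ and $a>\frac12$.

Write $Y=x_t-x_s$. Suppose that for some $q\ge0$, uniformly in $T,s,t$,
$$|E_T\Delta w(Y)|\le C\log^{-q}(e+t-s).\tag{18}$$
This is true for $q=0$. By Lemma 11 and (15), for $t-s\ge2$,
$$I(Y)\le C\log^{-1-q}(t-s).$$
Apply (13) to $f=\nabla w$. Since $|\nabla w|^2\le C|x|^{-\rho}$, (14) gives
$$|E_T\Delta w(Y)|\le C\,I(Y)^{(2+\rho)/4}.$$
So (18) holds with $(1+q)(2+\rho)/4$ in place of $q$.

Under this iteration, $1+q$ tends to $4/(2-\rho)$, which exceeds $2/\eta$. After finitely many steps we obtain, for some $\epsilon>0$ and all $t-s\ge2$,
$$E_Tw(Y)\le C\,I(Y)^{\eta/2}\le C\log^{-1-\epsilon}(t-s).$$
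Hence
$$E_TX_u\le C\int_0^\infty\frac{v\,dv}{(1+v)^2\log^{1+\epsilon}(e+v)}<\infty,$$
uniformly in $T$ and $u$. By (17), case 3 follows.

### 6.2 Weak coupling

We may assume $\gamma\le2$, so that $\theta<\frac12$. Choose $\eta$ as above, conjugate exponents $p,q>1$, and $0<\delta\le\frac18$ such that
$$\gamma+\frac\eta p\Big(\frac12-\theta\Big)-2\delta>2,\qquad2\delta<\frac\eta{2p}.\tag{19}$$
We control the interaction of the path with an arbitrary frozen past. Define
$$A(T)=\sup_{\ell\le T}\ \sup_y\ E_\ell\exp\Big(q\alpha\int_0^\ell dt\int_0^\infty dv\,W(x_t-y_v,t+v)\Big),$$
where $y$ runs over deterministic measurable paths.

**Claim.** For sufficiently small $\alpha$, independently of $T$, the bound $A(T)\le e^\delta$ implies $A(T)\le e^{\delta/2}$.

*Proof.* Assume $A(T)\le e^\delta$ and let $\ell\le T$. For a finite set $\Pi\subset(0,\ell)$, let $X_\Pi\ge0$ be the interaction of all pairs separated by a point of $\Pi$. Let $E_{\ell,\Pi}$ be the expectation with this interaction removed. Under it, the increments on different pieces are independent, and each piece has a law of the form (1).

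Conditioning successively on the earlier pieces gives $E_{\ell,\Pi}e^{qX_\Pi}\le e^{\delta|\Pi|}$. Since $E_{\ell,\Pi}e^{X_\Pi}\ge1$, Hölder's inequality yields
$$E_\ell G\le e^{\delta|\Pi|}(E_{\ell,\Pi}G)^{1/p}\qquad\text{for }0\le G\le1.\tag{20}$$
We also have
$$E_\ell e^{-X_u}=1/E_{\ell,\{u\}}e^{X_u}\ge e^{-\delta}.\tag{21}$$
So under $\mu_\ell$, more than half of $[0,\ell]$ is covered with probability at most $2\delta<e^{-1}$.

Let $0=t_0<t_1<\dots<t_N<\ell$. Cut at $t_1,\dots,t_N$, and cut each gap of length $u=t_i-t_{i-1}$ into $n=\lceil\log(e+u)\rceil$ equal pieces. In the cut model, with probability at least $1-e^{-n}$, some piece of that gap has uncovered length at least $u/(2n)$.

By (G) and $\eta<\min(d,2)$, for $R\ge1$ and any $y\in\mathbb R^d$,
$$E_{\ell,\Pi}\,w\Big(\frac{x_{t_i}-x_{t_{i-1}}-y}R\Big)\le e^{-n}+CR^\eta(n/u)^{\eta/2}\le C'R^\eta(n/u)^{\eta/2}.$$
Integrate out the gaps from last to first, and apply (20) once. For all $R_i\ge1$ and $y_i\in\mathbb R^d$ we get
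$$E_\ell\prod_{i=1}^Nw\Big(\frac{x_{t_i}-y_i}{R_i}\Big)\le\prod_{i=1}^NR_i^{\eta/p}f(t_i-t_{i-1}),\qquad f(u)=Cu^{-\eta/(2p)}(e+u)^{2\delta}.\tag{22}$$

Expand the exponential in $A(T)$ into time-ordered integrals, as in Khas'minskii's lemma. Use (22) with $R_i=(1+t_i+v_i)^\theta$, and note that $t_i+v_i\ge t_i-t_{i-1}$. This gives
$$A(T)\le\sum_{N\ge0}(q\alpha C_2)^N,\qquad C_2=\int_0^\infty(1+t)^{-\gamma+\theta\eta/p}\int_0^tf(u)\,du\,dt .$$
By (19), $C_2<\infty$. The claim follows. ∎

Adding a time interval of length at most $1$ changes each exponent by at most $C\alpha$, because $\gamma>1$. So $A(T+1)\le e^{C\alpha}A(T)$. Since $A(0)=1$, the claim gives by induction $A(T)\le e^{\delta/2}$ for all $T$, provided $\alpha$ is small.

Thus (21) and (22) hold for all $\ell$. By (17), case 4 follows, and Theorem 2 is proved.

## 7. Proofs of Theorem 3 and Corollary 4

**Proof of Theorem 3(a).** The Gaussian measure $\mathcal W_\varepsilon\propto e^{-\varepsilon\int|x_t|^2dt}\mathcal W$ has smaller covariance than $\mathcal W$. So $\mathcal W=\mathcal W_\varepsilon*\mathcal G'$ for a centred Gaussian $\mathcal G'$. By (2) and Theorem 1,
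$$E_{T,\varepsilon}|x_t|^2\le E_T|x_t|^2\le C.$$

To construct a Gibbs measure, extend $x\sim\mu_T$ by constants outside $[0,T]$, and shift time by a uniform point of $[0,T]$. The resulting laws have bounded second moments. By (3), they also satisfy $E|x_t-x_s|^4\le C|t-s|^2$. So they are tight. Any limit point $\mu$ as $T\to\infty$ is stationary and symmetric, and has finite variance.

Because $|W|\le C(1+t)^{-\gamma}$ is integrable, the Gibbs kernel on $[-S,S]$ maps bounded continuous functions to bounded continuous functions. For the same reason, the finite-volume kernels converge to it uniformly in total variation as both endpoints recede. Hence $\mu$ is invariant under each kernel, so it is a Gibbs measure. Its translate by $y$ is a Gibbs measure with mean $y$. ∎

**Proof of Theorem 3(b).** Let $\xi\ge2$. By (15), there are compactly supported $h$ with $h(0)=1$ and $\mathcal E_j(h)$ arbitrarily small, where $j=C(1+v)^{-\xi}$. For all $t$ beyond a threshold depending only on $h$, the proof of Lemma 11 gives, under $\mu_{T,\varepsilon}$,
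$$I(x_t)\le\mathcal E_j(h)+2d\varepsilon\|h\|_2^2.$$
By (14), $\mu_{T,\varepsilon}(|x_t|\le R)\le CR^{1/2}I(x_t)^{1/4}$. Let $T\to\infty$, then $\varepsilon\to0$, and then $\mathcal E_j(h)\to0$. The particle is not localized.

Under a Gibbs measure, the same integration by parts applies to the bridge on an interval containing the support of $h$. It gives $I(x_0)\le\mathcal E_j(h)$ for every such $h$. So $I(x_0)=0$, which contradicts (14). ∎

**Proof of Theorem 3(c).** By part (b), we may assume $\gamma\le2$. Since $w$ is positive and continuous, it suffices to show that the time average of $E_{T,\varepsilon}w(x_t)$ vanishes as $T\to\infty$ and then $\varepsilon\to0$. Since $\hat w\ge0$, (2) allows us to assume (16).

Put $F(\lambda)=\int_0^\infty e^{-\lambda u}f(u)\,du$, with $f$ from (22). The function $f$ is locally integrable and, by (19), tends to zero. So $\lambda F(\lambda)\to0$ as $\lambda\to0$. Expanding the exponential and using (22) gives
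$$E_T\exp\Big(\frac1{2F(\lambda)}\int_0^Tw(x_t)\,dt\Big)\le e^{\lambda T}\sum_{N\ge0}2^{-N}=2e^{\lambda T}.$$

By (2), $E_{T,\varepsilon}|x_t|^2$ is at most its value under $\mathcal W_\varepsilon$, which is at most $d/\sqrt{2\varepsilon}$. So the relative entropy of $\mu_{T,\varepsilon}$ with respect to $\mu_T$ is at most
$$-\log E_Te^{-\varepsilon\int|x_t|^2dt}=\int_0^\varepsilon\!\int_0^TE_{T,\varepsilon'}|x_t|^2\,dt\,d\varepsilon'\le CT\sqrt\varepsilon .$$
The entropy inequality with $\lambda=\sqrt\varepsilon$ now gives
$$\limsup_{T\to\infty}\frac1T\int_0^TE_{T,\varepsilon}w(x_t)\,dt\le C\sqrt\varepsilon\,F(\sqrt\varepsilon).$$
The right side tends to $0$ with $\varepsilon$. ∎

**Proof of Corollary 4.** Brownian rescaling of time by $L\ge1$ turns the coupling $\alpha/(1+t^\gamma)$ into one that is at least $\alpha L^{2+p/2-\gamma}/(1+t^\gamma)$. Also
$$|x|^p=c\int(1-\cos k\cdot x)\,|k|^{-d-p}dk .$$
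Replace $|k|^{-d-p}$ by $\min(|k|^{-d-p},N)$, apply (2), and let $N\to\infty$ by dominated convergence. The second moments of the rescaled model are then bounded by those of the product model with $J=1_{|k|\le1}/(1+t^\gamma)$ at coupling $c\alpha L^{2+p/2-\gamma}$. Fix $L$ so large that this coupling exceeds $\alpha_1$, and apply Theorem 1. ∎

## References

1. V. Betz, Existence of Gibbs measures relative to Brownian motion, *Markov Process. Related Fields* 9 (2003).
2. V. Betz and S. Polzer, A functional central limit theorem for polaron path measures, *Comm. Pure Appl. Math.* 75 (2022); arXiv:2106.06447.
3. V. Betz, T. Schmidt and M. Sellke, Mean square displacement of Brownian paths perturbed by bounded pair potentials, arXiv:2312.02709.
4. V. Betz, T. Schmidt and M. Sellke, Sub-diffusive regimes for long range self-interacting path measures, arXiv:2511.09472.
5. V. Betz and H. Spohn, A central limit theorem for Gibbs measures relative to Brownian motion, *Probab. Theory Related Fields* 131 (2005).
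6. M. P. A. Fisher and W. Zwerger, Ground-state symmetry of a generalized polaron, *Phys. Rev. B* 34 (1986).
7. J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity I, *Comm. Math. Phys.* 62 (1978).
8. J. Fröhlich and Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, *Comm. Math. Phys.* 59 (1978).
9. J. Fröhlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).
10. J. Ginibre, General formulation of Griffiths' inequalities, *Comm. Math. Phys.* 16 (1970).
11. A. Messager, S. Miracle-Solé and C. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, *Comm. Math. Phys.* 58 (1978).
12. C. Mukherjee and S. R. S. Varadhan, Identification of the polaron measure I, *Comm. Pure Appl. Math.* 73 (2020); arXiv:1802.05696.
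13. H. Osada and H. Spohn, Gibbs measures relative to Brownian motion, *Ann. Probab.* 27 (1999).
14. H. Spohn, Roughening and pinning transitions for the polaron, *J. Phys. A* 19 (1986).
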